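\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{geometry,amssymb,amsmath}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Least entropy in an isotopy class]{On the least entropy in an isotopy class of hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed embedded hypersurface of $\R^{n+1}$ is isotopic to one with entropy less than $\Lambda_1+\eps$ whose mean curvature flow has only spherical and cylindrical singularities. Here $\Lambda_1$ is the entropy of the circle and $\eps>0$ is arbitrary. For $n\le 5$ we determine the infimum of the entropy over the isotopy class of any connected closed hypersurface. It is always the entropy of a round sphere.
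\end{abstract}
\maketitle

\section{Introduction}

An upper bound on the Colding--Minicozzi entropy $\lambda(M)$ limits the singularities of the mean curvature flow of $M$, and through them the topology of $M$. The thresholds are the entropies $\Lambda_k$ of the round spheres $S^k$, the largest being $\Lambda_1\approx1.52$. For self shrinkers this principle is developed in \cite{CIMW,HW,MW}. Mramor \cite{Mr} carries it up to $\Lambda_1$ for asymptotically conical shrinkers in $\R^4$, and remarks that the known theory appears to be quantized by the $\Lambda_k$.

For general closed hypersurfaces, Bernstein and L.~Wang \cite{BW} showed that a $3$-sphere in $\R^4$ with entropy at most $\Lambda_2$ is isotopic to the round one. The work of Chodosh, Choi, Mantoulidis and Schulze \cite{CCMS2} and Daniels-Holgate \cite{DH} raised this bound to $\Lambda_1$. Removing the bound altogether is the smooth Schoenflies conjecture, so one would like to know how far above $\Lambda_1$ entropy continues to restrict topology.

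Our main result is that above $\Lambda_1$ it imposes no restriction at all, in any dimension.

\begin{thm}\label{thm1}
Let $n\ge2$, let $M^n\subset\R^{n+1}$ be a smooth closed embedded hypersurface, and let $\eps>0$. Then $M$ is ambient isotopic to a hypersurface $\widetilde M$ such that
\begin{enumerate}
\item $\lambda(\widetilde M)<\Lambda_1+\eps$;
\item every flow starting from $\widetilde M$ has, for all time, only multiplicity one spherical and cylindrical singularities.
\end{enumerate}
Both properties persist under small smooth perturbations of $\widetilde M$.
\end{thm}

In particular, for any fixed $\eps>0$, \emph{the Schoenflies conjecture for $3$-spheres of entropy less than $\Lambda_1+\eps$ is equivalent to the full conjecture}.

Part (2) is a form of Huisken's genericity conjecture in which the initial hypersurface may be moved by an isotopy. The conjecture itself allows only a small perturbation. It was proved in $\R^3$ in \cite{CCMS,CCS,BK}. Chodosh, Mantoulidis and Schulze \cite{CMS} proved it in $\R^4$ and $\R^5$ for entropy at most $2$, and in $\R^6$ for entropy at most $\Lambda_1$. Part (1) shows that their bound of $2$ can be met in every isotopy class.

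We can also make the quantization precise. Let $\sigma(M)$ be the infimum of $\lambda$ over the isotopy class of $M$. A \emph{compression of type $j$} is an ambient surgery on a $j$-sphere in $M$, along a $(j+1)$-disc lying on either side of $M$. Call $M$ \emph{$k$-reducible} if finitely many compressions of type at least $k$ turn it into the empty set. Let $k(M)\le n$ be the largest such $k$.

\begin{thm}\label{thm2}
Let $2\le n\le5$ and let $M^n\subset\R^{n+1}$ be closed, connected and embedded. Then $k(M)\ge1$ and
\[
\sigma(M)=\Lambda_{k(M)}\in\{\Lambda_n,\dots,\Lambda_2,\Lambda_1\}.
\]
The value is $\Lambda_1$ if $M$ is aspherical. When $n=3$ it is $\Lambda_1$ unless $M$ is isotopic to the round sphere or is diffeomorphic to a connected sum of one or more copies of $S^1\times S^2$.
\end{thm}

The lower bound here follows from the generic flow theory of \cite{CMS,DHS,SWX}. Our contribution is the matching upper bound, which holds in every dimension and has two ingredients.

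The first is that a compression of type $j\ge1$ can be undone without raising the entropy more than slightly above the larger of $\Lambda_j$ and its previous value. One inserts a thin tube whose ends flare out very slowly through round cones. The scheme is modeled on the surgery theorems for scalar curvature and the Yamabe invariant \cite{GL,ADH}; see \cite{BHH} for a related gluing of two-convex hypersurfaces. What makes it work for entropy is a sharp estimate for round cones, Lemma \ref{cone}.

Any hypersurface can be taken apart by compressions if type $0$ is allowed. But undoing a compression of type $0$ in this way inserts two nearby sheets, which have entropy close to $2$. The second ingredient is that type $0$ is never needed.

\begin{thm}\label{thm3}
For $n\ge2$, every closed embedded hypersurface of $\R^{n+1}$ is $1$-reducible.
\end{thm}

For $n=2$ this is classical. For $n\ge4$ it follows from the handle exchange technique of high dimensional topology, as in \cite{Lev}. The real case is $n=3$, where $2$-discs cannot be embedded by general position. There we view $M$ as a family of surfaces in $S^3$, a viewpoint also taken in \cite{AF}, and apply a theorem of Casson and Gordon on Heegaard splittings.

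These results do not decide the Schoenflies conjecture. We do not prove the lower bound of Theorem \ref{thm2} for $n\ge6$. Our hypersurfaces are not self shrinkers, so we also leave open the question in \cite{Mr} of whether a medium entropy shrinker with several ends must be a cylinder.

\section{Preliminaries}

Apart from some explicit noncompact models, hypersurfaces are smooth, closed and embedded. They may be disconnected or empty. Isotopies are ambient, and we identify a hypersurface with its area measure. The entropy \cite{CM} of an $n$-dimensional measure $\mu$ is
\[
\lambda(\mu)=\sup_{x_0,\ t_0>0}F_{x_0,t_0}(\mu),\qquad
F_{x_0,t_0}(\mu)=(4\pi t_0)^{-n/2}\int e^{-|x-x_0|^2/4t_0}\,d\mu .
\]
It is unchanged by similarities and by products with Euclidean factors, and it does not increase under mean curvature flow. By \cite{St},
\[
2>\Lambda_1>\Lambda_2>\dots>\sqrt2 .
\]
Measures $\mu_i$ have \emph{bounded area ratios} if $\mu_i(B_R(x))\le CR^n$ for all $i$, $x$ and $R$. For such measures, weak convergence implies convergence of the functionals $F_{x_0,t_0}$, locally uniformly in $(x_0,t_0)$.

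By a \emph{flow} we mean a unit-regular, cyclic, integral Brakke flow $(\mu_t)_{t\ge0}$. It starts from $M$ if $\mu_0=M$. Every hypersurface starts a flow, a sequence of flows with bounded entropy subconverges to a flow, and the support of a flow lies in the level set flow of its initial support; see \cite{I} and \cite[Section 2]{CCMS}.

Call a point of the support at positive time \emph{generic} if it is regular or has a tangent flow that is a multiplicity one shrinking $S^j\times\R^{n-j}$ with $1\le j\le n$. We say that $M$ \emph{flows generically} if all such points of all flows starting from $M$ are generic. We use the following consequence of the uniform mean convex neighborhood theorem of Bamler and Lai. The case of a regular limit point is White's theorem \cite{W}.

\begin{thm}[\cite{BL}]\label{stab}
Let flows $\mathcal M_i$ with bounded entropy converge to $\mathcal M$, and let points $X_i$ of their supports converge to a generic point of $\mathcal M$. Then $X_i$ is generic for all large $i$.
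\end{thm}

This is needed only for part (2) of Theorem \ref{thm1}.

Next we define compressions. Let $M$ lie in an $(n+1)$-manifold and let $0\le j\le n$. Suppose $h\cong D^{j+1}\times D^{n-j}$ is an embedded handle with $h\cap M=S^j\times D^{n-j}$. Replace this part of $M$ by $D^{j+1}\times S^{n-j-1}$ and round the corners. The result $M_D$ is the \emph{compression of type $j$} along the core $D=D^{j+1}\times\{0\}$. Up to isotopy it depends only on $D$. Any embedded disc which meets $M$ transversely, and exactly in its boundary, is such a core. A compression of type $n$ deletes a component that bounds a smooth ball containing no other component.

For $j<n$, compressing $M_D$ along the cocore $D^*=\{0\}\times D^{n-j}$ recovers $M$. Thus
\begin{equation}\label{inverse}
\text{the inverse of a compression of type $j<n$ has type $n-1-j$.}
\end{equation}
The property of being $k$-reducible is preserved by ambient diffeomorphisms, so we may insert isotopies between compressions. The next statement, needed only for the lower bound in Theorem \ref{thm2}, combines three known results.

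\begin{thm}[\cite{CMS,DHS,SWX}]\label{gen}
Let $2\le n\le5$ and let $M\subset\R^{n+1}$ be connected with $\lambda(M)\le\Lambda_1$. Then arbitrarily $C^2$-small perturbations of $M$ start a flow with finitely many singular points, all generic. Passing a singular point modeled on $S^j\times\R^{n-j}$ changes the isotopy class by a compression of type $j$.
\end{thm}

Indeed, \cite{CMS} gives a perturbation with only generic singularities. Daniels-Holgate, Hershkovits and Sz\'ekelyhidi \cite{DHS} perturb further to make them finite in number and either spherical or nondegenerate. Sun, Z.~Wang and Xue \cite{SWX} show that near a nondegenerate singularity the flow changes as the level sets of a Morse function do.

It is convenient to do the topology in $S^{n+1}$, and nothing is lost by this.

\begin{lem}\label{infinity}
Let $M$ be $k$-reducible in $S^{n+1}$, and let $B$ be a point or a smooth closed ball disjoint from $M$. Then $M$ is $k$-reducible in $S^{n+1}\setminus B$. In particular, the union of two $k$-reducible hypersurfaces separated by a round sphere is $k$-reducible.
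\end{lem}

\begin{proof}
The complement of a ball is diffeomorphic to the complement of its center by a map that is the identity near $M$. So the two cases are equivalent, and we take $B=\{p\}$. We induct on the number of compressions. Let $D$ be the first disc.

If $p\notin D$, apply the inductive hypothesis to $M_D$. When the type is less than $n$, a small isotopy of $D$ arranges that $p\notin D$. In the remaining case $D$ is a ball containing $p$. By induction we can reduce $M_D=M\setminus\partial D$ inside $S^{n+1}\setminus D$. The closure of this set is a smooth ball by the disc theorem, so we can then delete $\partial D$.
\end{proof}

Finally we recall two facts about surfaces in $3$-manifolds. A $2$-disc along which a surface $\Sigma$ can be compressed is \emph{essential} if its boundary does not bound a disc in $\Sigma$. Let $c(\Sigma)$ be the sum of the squares of the genera of the components of $\Sigma$. Essential compressions lower $c$. The other compressions of types $1$ and $2$ preserve it.

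\begin{itemize}
\item[(A)] If $\Sigma\subset S^3$ and $c(\Sigma)>0$, then $\Sigma$ has an essential disc. This follows from the loop theorem and an innermost circle argument; see \cite{Hat}.
\item[(B)] Let $\Sigma_0$ be a closed connected orientable surface. Let $N=V\cup_{\Sigma_0}V'$, where each of $V$, $V'$ is a collar of $\Sigma_0$ with $2$-handles attached on the far side. Suppose that both $V$ and $V'$ contain essential discs for $\Sigma_0$, and that every such disc in $V$ meets every such disc in $V'$. Then $\partial N$ has no essential disc in $N$.
\end{itemize}

Once the spheres in $\partial N$ are capped off, (B) is the theorem of Casson and Gordon \cite{CG} that a manifold with a nontrivial strongly irreducible Heegaard splitting has incompressible boundary.

\section{Proof of Theorem \ref{thm3}}

By Lemma \ref{infinity} we may work in $S^{n+1}$. A \emph{region} is the closure of a component of the complement of the hypersurface. Each component of the hypersurface separates, so the regions are the vertices of a tree whose edges are the components.

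When $n=2$, apply (A) until only spheres remain. Then delete them, innermost first, by Alexander's theorem. From now on $n\ge3$. Both remaining cases rest on the following lemma.

\begin{lem}\label{sc}
Let $n\ge3$. If every component of $M\subset S^{n+1}$ is simply connected, then $M$ is $1$-reducible.
\end{lem}

\begin{proof}
Choose a region $X$ with connected boundary $N$. It suffices to remove $N$ and then induct on the number of components. By van Kampen's theorem $\pi_1(X)$ is a free factor of $\pi_1(S^{n+1})$, so $X$ is simply connected.

Take a handle decomposition of $X$ relative to $N$, ordered by index and without $0$-handles. Moving $N$ across a handle of index $i$ is a compression of type $i-1$, and moving it across all the handles removes it. So only the $1$-handles need attention.

We may take their cores to be disjoint properly embedded arcs in $X$. Since $X$ is simply connected and $N$ is connected, these arcs are properly homotopic to standard semicircles in disjoint small balls centered on $N$. Since $\dim X\ge4$, a generic such homotopy is an isotopy. We may therefore assume that the cores are these semicircles.

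Let $N'$ be the compression of $N$ along one of them. The half disc spanned by the semicircle gives the core of a $2$-handle which cancels the $1$-handle. So a compression of type $1$ takes $N'$ back to $N$, up to an isotopy supported in the small ball. By \eqref{inverse}, $N'$ can therefore be obtained from $N$ by a compression of type $n-2\ge1$. We make this substitution for each $1$-handle.
\end{proof}

This already proves Theorem \ref{thm3} for embedded $3$-spheres in $\R^4$.

\subsection{First case: $n\ge4$}

Choose finitely many disjoint embedded circles in $M$ which normally generate the fundamental group of each component. The ambient dimension is at least $5$. So by general position the circles bound disjoint embedded $2$-discs that are transverse to $M$, also along their boundaries. Let $E$ be the union of these discs. Then $E\cap M$ is a finite union of circles which includes $\partial E$.

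A circle that is innermost in $E$ bounds a disc $D\subset E$ whose interior misses $M$. Compress along $D$, using a thin handle that meets $E$ only in $D$. The new hypersurface meets $E$ in the same circles as before, except for $\partial D$. Repeat until no circle is left.

As an abstract manifold, the result is obtained from $M$ by surgery on all the circles of $E\cap M$. In dimension $n\ge4$, surgery on a circle preserves connectedness and divides the fundamental group by the normal closure of that circle. So every component is now simply connected, and Lemma \ref{sc} applies.

\subsection{Second case: $n=3$}

Write $S^4$, minus two poles not on $M$, as $S^3\times\R$, so that the levels are round spheres. In this subsection \emph{reducible} means $1$-reducible in $S^4$.

A \emph{reduction} $\rho$ of a surface $\Sigma\subset S^3$ is a sequence of compressions of types $1$ and $2$,
\[
\Sigma=\Sigma^0,\ \Sigma^1,\ \dots,\ \Sigma^l=\emptyset,
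\]
along handles $h_1,\dots,h_l$. The discs need not be essential. Every surface has a reduction, by the case $n=2$. We write $(D,\rho)$ for compression along $D$ followed by a reduction $\rho$ of $\Sigma_D$. The \emph{cap} of $\rho$ is
\[
C_\rho=\bigcup_{i=1}^{l}\big(\Sigma^{i-1}\times[i-1,i]\big)\cup\big(h_i\times\{i\}\big),
\]
with corners rounded. It is a $3$-manifold with boundary $\Sigma\times\{0\}$, obtained from a collar of $\Sigma$ by attaching $2$-handles and $3$-handles. Let $\overline C_\rho$ be its mirror image in the level $0$. Two reductions of $\Sigma$ determine a closed hypersurface
\[
M(\rho,\rho')=\overline C_\rho\cup C_{\rho'}\subset S^4.
\]

Reductions allow us to cut a hypersurface along a level. Suppose that $M$ is the product $\Sigma\times[-1,1]$ near the level $0$, and that $h$ is the handle of a compression of $\Sigma$ of type $j$ along $D$. Then $h\times[-a,a]$ is the handle of a compression of $M$ of the same type. It replaces $\Sigma\times[-a,a]$ by
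\begin{equation}\label{cut}
\big(h\times\{-a\}\big)\cup\big(\Sigma_D\times[-a,a]\big)\cup\big(h\times\{a\}\big).
\end{equation}
Repeat this along a reduction $\rho$, with smaller and smaller $a$. Up to isotopy, $M$ is replaced by two hypersurfaces separated by a level sphere: its lower half capped by $C_\rho$, and its upper half capped by $\overline C_\rho$. If both are reducible, then so is $M$, by Lemma \ref{infinity}.

Now arrange that the height is a Morse function on $M$ with distinct critical values. Cut at one regular level between each two consecutive critical values. Each resulting piece consists of a part of $M$ with a single critical point, together with two caps. A critical point of index $2$ or $3$ changes the level surface by a compression of type $1$ or $2$ as the height increases. One of index $1$ or $0$ does the same as the height decreases. So the middle part can be absorbed into one of the caps, and each piece is isotopic to some $M(\rho,\rho')$. The following lemma therefore completes the proof.

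\begin{lem}\label{two}
For every surface $\Sigma\subset S^3$ and any two reductions $\rho,\rho'$ of $\Sigma$, the hypersurface $M(\rho,\rho')$ is reducible.
\end{lem}

\begin{proof}
Write $\rho\sim\rho'$ if $M(\rho,\rho')$ is reducible. This relation has three formal properties.

\begin{enumerate}
\item[(i)] \emph{If $\rho\sim\rho'$ are reductions of $\Sigma_D$, then $(D,\rho)\sim(D,\rho')$.} If $D$ is a $2$-disc, then by \eqref{cut} the hypersurface $M((D,\rho),(D,\rho'))$ is the compression of $M(\rho,\rho')$ along the arc $D^*\times\{0\}$. By \eqref{inverse} this is undone by a compression of type $2$. If $D$ is a ball, the two hypersurfaces differ by the boundary of an empty $4$-ball, which is deleted by a compression of type $3$.

\item[(ii)] \emph{The relation is an equivalence relation.} It is reflexive by (i) and induction on length, and symmetric by reflection. It is transitive because cutting $M(\rho,\rho'')$ at the level $0$ along $\rho'$ produces $M(\rho,\rho')$ and $M(\rho',\rho'')$.

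\item[(iii)] \emph{If $D$ and $D'$ are disjoint, then $(D,D',\rho)\sim(D',D,\rho)$.} The two caps are isotopic relative to their boundary, since we can exchange the heights of two disjoint handles. Now use reflexivity.
\end{enumerate}

We also need a standard cut and paste fact.

\begin{enumerate}
\item[(iv)] \emph{Let $D$ be an essential disc and let $E$ be any compressing $2$-disc in the same region. Then there are essential discs $D=D_0,\dots,D_l$ in that region, with consecutive ones disjoint and with $D_l\cap E=\emptyset$.} Make the discs transverse. Take a subdisc of $E$ cut off by an innermost circle of $D\cap E$, or by an outermost arc if there are no circles. Surgery of $D$ along this subdisc yields at least one essential disc. After a small push, that disc is disjoint from $D$ and meets $E$ in fewer components. Repeat.
\end{enumerate}

We induct on $c=c(\Sigma)$. Each component of $M(\rho,\rho')$ is obtained from a thickened component of $\Sigma$ by attaching $2$-handles and $3$-handles. So if $c=0$ all components are simply connected, and Lemma \ref{sc} applies. Let $c>0$ and assume the lemma for all smaller values.

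\medskip
\emph{Step 1: any two reductions that begin with essential discs are equivalent.}

By (i) and the inductive hypothesis, all reductions beginning with a given essential disc $D$ are equivalent. Call their class $[D]$. By (iii), disjoint essential discs have the same class. By (iv), so do essential discs in the same region.

Suppose that $[D]\ne[D']$. Then $D$ and $D'$ intersect, and they lie in different regions $X$ and $Y$. So their boundaries lie on the unique component $\Sigma_0=X\cap Y$. Every essential disc in $X$ has class $[D]$, and every one in $Y$ has class $[D']$. Hence each of the former meets each of the latter, and all of them have boundary on $\Sigma_0$. There is no essential disc in a third region, since it would be disjoint from both $D$ and $D'$.

Starting with $D$, compress $\Sigma_0$ into $X$ along essential discs for as long as possible. This sweeps out a submanifold $V\subset X$, which is a collar of $\Sigma_0$ with $2$-handles attached. The boundary of $\overline{X\setminus V}$ has no essential disc in $\overline{X\setminus V}$. For the new boundary components this holds by maximality. For the old ones it holds because such a disc would be an essential disc in $X$ with boundary off $\Sigma_0$. Construct $V'\subset Y$ in the same way, starting with $D'$, and put $N=V\cup V'$.

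By (B), $\partial N$ has no essential disc in $N$. So the surface $(\Sigma\setminus\Sigma_0)\cup\partial N$ has no essential disc in any of its regions. By (A) it is a union of spheres. In particular $N$ is a connected region of $S^3$ bounded by spheres, and so it is simply connected.

Let $\rho$ be a reduction of $\Sigma$ that begins with the compressions forming $V$, and let $\rho'$ be one that begins with those forming $V'$. The component of $M(\rho,\rho')$ containing $\Sigma_0$ is a copy of $N$ with $2$-handles and $3$-handles attached. The other components come from the spheres $\Sigma\setminus\Sigma_0$. So all components are simply connected, and Lemma \ref{sc} gives $\rho\sim\rho'$. This contradicts $[D]\neq[D']$.

\medskip
\emph{Step 2: every reduction is equivalent to one that begins with an essential disc.}

We prove this for all surfaces with the given value of $c$ at once. We induct on the number of compressions preceding the first essential one. Let $\rho=(E,\rho_1)$, where $E$ is a ball or an inessential disc, so that $c(\Sigma_E)=c$.

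There is an essential disc $D$ for $\Sigma$ disjoint from $E$. To see this, start with any essential disc. If $E$ is a ball, the two are already disjoint. If $E$ is a disc in the same region, use (iv). If $E$ is a disc in another region, isotope $\partial D$ off the disc in $\Sigma$ bounded by $\partial E$.

The disc $D$ remains essential for $\Sigma_E$. By the inner induction and Step 1, applied to $\Sigma_E$, we have $\rho_1\sim(D,\rho_2)$ for some $\rho_2$. Then (i) and (iii) give
\[
\rho\sim(E,D,\rho_2)\sim(D,E,\rho_2).
\]
Steps 1 and 2 together complete the induction on $c$.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

We now rebuild a hypersurface from the empty set by undoing its compressions one at a time. Fix $j\ge1$. For $0<\theta\le\pi/2$ consider the round cone
\[
K_\theta=\{(l\sin\theta\,\omega,\ l\cos\theta):\ l\ge0,\ \omega\in S^j\}\subset\R^{j+1}\times\R .
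\]
These cones interpolate between a thin tube and a hyperplane. The point is that they do so at no cost in entropy.

\begin{lem}\label{cone}
For every $\theta$ we have $\lambda(K_\theta)\le\Lambda_j$.
\end{lem}

\begin{proof}
By scaling, it suffices to bound $F_{(a,b),1}(K_\theta)$ for $(a,b)\in\R^{j+1}\times\R$. Let $G(r)=F_{a,1}(S^j(r))$, so that $G\le\Lambda_j$. Up to a positive constant factor,
\[
G(r)=r^je^{-r^2/4}Z(|a|r/2),\qquad\text{where}\quad Z(s)=\int_{S^j}e^{s\omega_1}\,d\omega .
\]
We claim that
\begin{equation}\label{logc}
(\log G)''\le-\tfrac12 .
\end{equation}
Put $m=Z'/Z$ and $v=m'$. Both are positive for $s>0$, because $v$ is a variance and $m(0)=0$. The claim follows once we show that $q=s^2v$ is at most $j$.

Since $Z''+\frac jsZ'=Z$, we have $v=1-m^2-jm/s$. Differentiating gives
\[
v'=-2mv-\frac js\Big(v-\frac ms\Big).
\]
It follows that
\[
\Big(s^{j+1}\big(v-\tfrac ms\big)\Big)'=-2s^{j+1}mv<0,
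\qquad
q'=\frac{(2-j)q}{s}-2mq+jm .
\]
The first identity shows that $q<sm$ for $s>0$. Now $q(0)=0$. At a first point where $q=j$ we would have $q'\ge0$, whereas
\[
q'=\frac js\,(2-j-sm)<\frac js\,(2-2j)\le0 .
\]
So $q<j$, which proves \eqref{logc}.

Let $r_*>0$ be the point where $G$ is largest. Then \eqref{logc} gives $G(r)\le\Lambda_je^{-(r-r_*)^2/4}$. Therefore
\begin{align*}
F_{(a,b),1}(K_\theta)&=\frac1{\sqrt{4\pi}}\int_0^\infty G(l\sin\theta)\,e^{-(l\cos\theta-b)^2/4}\,dl\\
&\le\frac{\Lambda_j}{\sqrt{4\pi}}\int_{\R}e^{-\left((l\sin\theta-r_*)^2+(l\cos\theta-b)^2\right)/4}\,dl\ \le\ \Lambda_j .
\end{align*}
The last step holds because a line in the plane has entropy $1$.
\end{proof}

A \emph{$j$-model} is, up to a rigid motion, one of the following, taken with multiplicity one: the empty set, a hyperplane, or the product of a Euclidean factor with a round $j$-sphere or with some $K_\theta$. By Lemma \ref{cone}, every $j$-model has entropy at most $\Lambda_j$.

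Next we build the flared end of a tube. Fix a smooth nondecreasing function $\vartheta$ equal to $0$ on $(-\infty,0]$ and to $\pi/2$ on $[1,\infty)$. For $\eta>0$ put $L=e^{1/\eta}$, and define
\[
\theta(l)=0\quad\text{for } l\le1,\qquad \theta(l)=\vartheta(\eta\log l)\quad\text{for } l>1 .
\]
Let $(r(l),z(l))$, $l\in\R$, be the curve with $r'=\sin\theta$ and $z'=-\cos\theta$, normalized by $r(0)=1$ and $z(L)=0$. Rotating it gives a smooth hypersurface
\[
T_\eta=\{(r(l)\omega,\ z(l)):\ l\in\R,\ \omega\in S^j\}\subset\R^{j+1}_y\times\R_z .
\]
It agrees with the cylinder $|y|=1$ where $z\ge L$, and with the hyperplane $z=0$ where $|y|\ge L$.

\begin{lem}\label{flare}
The $T_\eta$ have bounded area ratios. If $\eta_i\to0$, then for arbitrary points $x_i$ and scales $\tau_i>0$, a subsequence of $(T_{\eta_i}-x_i)/\tau_i$ converges as measures to a $j$-model.
\end{lem}

\begin{proof}
Both $r$ and $z$ are monotone, so each arc of the profile curve is at most $\sqrt2$ times as long as its chord. Hence the orbits which meet a ball of radius $R$ correspond to an arc of length at most $2\sqrt2R$. Each orbit meets the ball in $j$-volume at most $CR^j$. This gives the area ratio bound.

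If the limit is not empty, we may assume that $x_i\in T_{\eta_i}$, with parameter $l_i$. By the chord bound, only the parameters $l_i+\tau_is$ with $s$ bounded contribute to a given compact set. The rescaled profile has angle $\theta_i(s)=\theta(l_i+\tau_is)$, and
\[
|\theta'(l)|\le \frac{C\eta}{\max(1,|l|)} .
\]

Suppose first that $\max(1,|l_i|)/\tau_i\to\infty$. Then $\theta_i'\to0$ locally uniformly, so the profiles converge in $C^1$ to a complete line. If $r(l_i)/\tau_i\to\infty$, the limit hypersurface is a hyperplane. Otherwise the line lies in the half plane $r\ge0$, so it is parallel to the axis. The limit is then a cylinder, or the zero measure if the line is the axis itself.

Suppose instead that $\max(1,|l_i|)/\tau_i$ stays bounded. After recentering we may take $l_i=0$. Then $\theta_i=0$ for $s\le0$. For $s>0$ we have $|\theta_i'|\le C\eta_i/s$, so there $\theta_i$ subconverges to a constant $\theta_\infty$. If $\tau_i$ is bounded, then $\theta_\infty=0$ and the limit is a cylinder. If $\tau_i\to\infty$, the part $s\le0$ collapses to the axis and carries no measure in the limit. The part $s>0$ converges to a copy of $K_{\theta_\infty}$, or to zero if $\theta_\infty=0$.
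\end{proof}

We say that hypersurfaces $M_i$ \emph{converge to $M'$ through $j$-models} if the following hold:
\begin{itemize}
\item they lie in a fixed ball, have bounded area ratios, and converge to $M'$ as measures;
\item for any points $x_i$ and any $\tau_i\to0$, a subsequence of $(M_i-x_i)/\tau_i$ converges to a $j$-model.
\end{itemize}

\begin{lem}\label{tube}
Suppose that $M'$ is isotopic to a compression of $M$ of type $j\ge1$. Then there are hypersurfaces $M_i$, all isotopic to $M$, which converge to $M'$ through $j$-models.
\end{lem}

\begin{proof}
Applying the isotopy to $M$, we may assume that $M'=M_D$. If $j=n$, let $M_i$ be the union of $M'$ with a round sphere of radius tending to zero about an interior point of $D$.

Let $j<n$. Then $M$ is the compression of $M'$ along the $(n-j)$-disc $P=D^*$. After an isotopy of $P$, we may assume that it meets $M'$ orthogonally. Extend $P$ slightly past its boundary to an open disc $\widehat P$. Let $z$ be the signed distance to $\partial P$ in $\widehat P$, positive inside $P$. For small $r_0$ there is an embedding
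\[
\Psi:\widehat P\times B^{j+1}_{r_0}\to\R^{n+1}
\]
with $\Psi(p,0)=p$ and $\Psi^{-1}(M')=\partial P\times B_{r_0}^{j+1}$, whose differential is an isometry along $\widehat P\times\{0\}$.

To construct $\Psi$, start with the normal exponential map of $\widehat P$ in an orthonormal frame. Near $\partial P$ use coordinates $(p',z,y)$ with $p'\in\partial P$. The preimage of $M'$ is a graph $z=g(p',y)$, and $g=O(|y|^2)$ by orthogonality. Now precompose with $z\mapsto z+\chi(z)g(p',y)$, where $\chi$ is a cutoff equal to $1$ near $0$.

Choose $\eta_i\to0$, and then $\delta_i>0$ such that $d_i=\delta_ie^{1/\eta_i}\to0$. Define $M_i$ by replacing the part of $M'$ in the image of $\Psi$ with
\[
\Psi\big(\{(p,y):\ (y,z(p))\in\delta_iT_{\eta_i}\}\big).
\]
This set agrees with $M'$ where $|y|\ge d_i$, and with the tube $|y|=\delta_i$ where $z\ge d_i$. So for large $i$ the hypersurface $M_i$ is smooth. It is the compression of $M'$ along $P$ with a particular rounding of the corner, and so it is isotopic to $M$.

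Cover $P$ by finitely many fixed charts coming from $\Psi$. In each of them $M_i$ is a piece of $\delta_iT_{\eta_i}\times\R^{n-j-1}$. So the $M_i$ have bounded area ratios by Lemma \ref{flare}. They differ from $M'$ only within distance $Cd_i$ of $P$, where their area is $O(d_i^{\,j})$. Hence $M_i\to M'$ as measures.

Finally let $\tau_i\to0$. We may assume that $x_i\to x$. If $x\notin P$, any limit of $(M_i-x_i)/\tau_i$ is a hyperplane or empty. If $x\in P$, use such a chart whose differential at $x$ is an isometry. After rescaling about $x_i$, the charts converge smoothly to a Euclidean isometry. So the limit is a $j$-model by Lemma \ref{flare}.
\end{proof}

\begin{lem}\label{limit}
Suppose that $M_i$ converges to $M'$ through $j$-models. Then
\[
\limsup_{i\to\infty}\lambda(M_i)\le\max(\lambda(M'),\Lambda_j).
\]
If $M'$ flows generically, then so does $M_i$ for all large $i$.
\end{lem}

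\begin{proof}
Choose $(x_i,t_i)$ with $F_{x_i,t_i}(M_i)\ge\lambda(M_i)-1/i$, and pass to a subsequence. If $t_i\to0$, rescale by $\tau_i=\sqrt{t_i}$. These values then converge to $F_{0,1}$ of a $j$-model, which is at most $\Lambda_j$. If $(x_i,t_i)\to(x,t)$ with $t>0$, they converge to $F_{x,t}(M')\le\lambda(M')$. In the remaining cases they tend to zero. This proves the first claim.

For the second, suppose that along a subsequence there are flows $\mathcal M_i$ starting from $M_i$ with nongeneric points $X_i=(x_i,t_i)$. By comparison with a large sphere, the $X_i$ stay bounded.

If $t_i\to t>0$, then the flows subconverge to a flow starting from $M'$. By upper semicontinuity of the Gaussian density, the $X_i$ subconverge to a point of its support. That point is generic by assumption, which contradicts Theorem \ref{stab}.

If $t_i\to0$, translate by $-x_i$ and rescale parabolically so that $X_i$ becomes $(0,1)$. The flows subconverge to a flow $(\mu_t)$ which starts from a $j$-model $Q$ and has $(0,1)$ in its support. In particular $Q$ is not empty. The support of $\mu_t$ lies in the level set flow $Q_t$ of $Q$.

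If $Q$ is a round cylinder or sphere, then $Q_t$ is the shrinking one. Otherwise $Q$ is an entire Lipschitz graph. Then $Q_t$ is the smooth graphical solution of Ecker and Huisken \cite{EH}, as one sees by using the vertical translates of that solution as barriers. In both cases $Q_t$ is smooth and connected for $0<t<1$.

By the constancy theorem, $\mu_t$ is an integer multiple of $Q_t$ for almost every $t<1$. The multiple is nonzero because the flow reaches time $1$. It is less than $2$ because $\lambda(\mu_t)\le\Lambda_j<2$. So $\mu_t=Q_t$ for almost every $t<1$. The point $(0,1)$ therefore either has density one, and is regular, or has a multiplicity one spherical or cylindrical tangent flow. This again contradicts Theorem \ref{stab}.
\end{proof}

The same proof applies when $M_i\to M'$ in $C^2$. All nonempty small scale limits are then hyperplanes. So entropy is upper semicontinuous under $C^2$ convergence, and flowing generically is an open condition.

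\begin{proof}[Proof of Theorem \ref{thm1}]
We prove a more precise statement, for every $n\ge2$ and $1\le k\le n$:
\begin{itemize}
\item[($*$)] if $M$ is $k$-reducible, then it is isotopic to a hypersurface which flows generically and has entropy less than $\Lambda_k+\eps$.
\end{itemize}
We induct on the number of compressions. The statement is trivial for the empty set. Let the first compression be along $D$, of type $j\ge k$. By induction, $M_D$ is isotopic to a hypersurface $M'$ which flows generically and satisfies $\lambda(M')<\Lambda_k+\eps$. Take $M_i$ from Lemma \ref{tube}. Since $\Lambda_j\le\Lambda_k$, Lemma \ref{limit} shows that $M_i$ has both properties for large $i$. This proves ($*$).

By Theorem \ref{thm3}, statement ($*$) applies to every $M$ with $k=1$. Stability under perturbation was noted above.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $k=k(M)$. Theorem \ref{thm3} gives $k\ge1$, and ($*$) gives $\sigma(M)\le\Lambda_k$.

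Suppose that some hypersurface isotopic to $M$ has entropy less than $\Lambda_k$. Since $\Lambda_k\le\Lambda_1$, Theorem \ref{gen} applies to it, and we may take the perturbation so small that the entropy stays below $\Lambda_k$. Every singularity model $S^j\times\R^{n-j}$ of the resulting flow satisfies $\Lambda_j<\Lambda_k$, so $j>k$. The flow becomes extinct, so $M$ is reduced to the empty set by compressions of type greater than $k$. This contradicts the definition of $k$. Hence $\sigma(M)=\Lambda_k$.

For the last assertions, suppose that $k\ge2$. The trace of the compressions is a compact manifold $W$ with $\partial W=M$, obtained from a collar of $M$ by attaching handles of index at least $3$. So $\pi_1(M)\to\pi_1(W)$ is an isomorphism. If $M$ were aspherical, its identity map would extend to a retraction $W\to M$. No compact manifold retracts onto its boundary, so aspherical hypersurfaces have $k=1$.

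When $n=3$, turning the decomposition upside down shows that $W$ has only $0$-handles and $1$-handles. Since $M$ is orientable, it is $S^3$ or a connected sum of copies of $S^1\times S^2$. If it is $S^3$, then $\sigma(M)<\Lambda_1$ implies that it is isotopic to the round sphere, by \cite{CCMS2,DH}.
\end{proof}

\end{document}
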